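\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\z}{\mathsf{z}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Asymptotics of planar determinants with a general potential\\ and discontinuities along smooth curves}
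\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain large $n$ asymptotics for the joint moment generating function of counting statistics in the random normal matrix model. Neither the potential nor the counting sets are assumed to be rotation-invariant. For finitely many smooth curves in the bulk, together with a curve that follows the edge of the droplet at distance of order $n^{-1/2}$, we prove an expansion to all orders in $n^{-1/2}$ and compute it through the constant term. This extends a theorem of Charlier on circles in the Mittag-Leffler ensemble. We also treat curves that cross the edge. Each crossing produces a term of order $\log n$, and we determine the constant, in which the crossing points interact as Fisher-Hartwig singularities do.
\end{abstract}

\section{Introduction and statement of results}

The object of this paper is the determinant
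\begin{equation}\label{Dn}
D_n(\omega):=\det\Big(\int_\C z^j\bar z^k\,\omega(z)w_0(z)\,d^2z\Big)_{j,k=0}^{n-1},\qquad w_0(z):=|z|^{2\alpha}e^{-nQ(z)},\quad \alpha>-1,
\end{equation}
where $Q$ is a real potential and $\omega$ jumps across the boundaries of some sets $A_1,\dots,A_p\subset\C$:
\[
\omega=e^f,\qquad f=\sum_{j=1}^p u_j\mathbf 1_{A_j}.
\]
If $z_1,\dots,z_n$ have joint density proportional to $\prod_{j<k}|z_k-z_j|^2\prod_j w_0(z_j)$ and $\N(A):=\#\{j:z_j\in A\}$, then
\[
\E\Big[\prod_{j=1}^pe^{u_j\N(A_j)}\Big]=\frac{D_n(\omega)}{D_n(1)} .
\]

\medskip For weights on a line or a circle, jumps are covered by the Fisher-Hartwig theory, see e.g.\ \cite{DIK}. In the plane, precise results have relied on rotation invariance, which makes the matrix in \eqref{Dn} diagonal. Following \cite{Lacroix,FL}, Charlier \cite{Ch} treated $Q=|z|^{2b}$ and centered disks, through the term of order $n^{-1/2}$ and with error $O((\log n)^2/n)$. Merging circles and hard edges were then studied in \cite{CL,ACCL}, and Noda \cite{N1,N2} reached the constant term for general radial potentials.

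\medskip Less is known without symmetry. On compact K\"ahler manifolds and in the Bargmann space, where there is no edge, Charles and Estienne \cite{CE} proved two-term asymptotics for traces of H\"older functions of a Toeplitz operator with an indicator symbol. They also proved complete expansions for polynomial functions, hence for each cumulant; see \cite{Ap} for an extension. For general $Q$, Marzo, Molag and Ortega-Cerd\`a \cite{MMO} found the leading term of the variance, both in the bulk and for microscopic dilations of the droplet. For sets that cross the edge, a logarithmic term was found in the physics literature on quantum Hall droplets by Estienne and St\'ephan \cite{ES}. We know of no rigorous asymptotics for \eqref{Dn} through the constant term in that situation.

\medskip For $\tau$ near $1$, let $\check Q_\tau$ be the largest subharmonic function below $Q$ that is at most $\tau\log|z|^2+O(1)$ at infinity. Put $S_\tau:=\{\check Q_\tau=Q\}$, $S:=S_1$ and $\rho:=\partial\dbar Q$. We make two assumptions.
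\begin{itemize}
\item[(A1)] $Q$ is continuous, $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$, and $0\in\inte S$. In a neighborhood of $S$, $Q$ is subharmonic and, except possibly at $0$, it is $C^\infty$ with $\rho>0$.
\item[(A2)] $Q$ is real-analytic near $\partial S$. For $\tau$ near $1$, $S_\tau$ is the closed region bounded by an analytic Jordan curve. The conformal maps $\phi_\tau:\C\setminus S_\tau\to\{|w|>1\}$ with $\phi_\tau'(\infty)>0$ extend univalently to a fixed neighborhood of $\partial S$ and depend smoothly on $\tau$.
\end{itemize}
This is the regular one-component setting of \cite{HW}, except that a singularity is allowed at $0$. In particular $Q=|z|^{2b}$ is included for all $b>0$. The equilibrium measure is $d\mu=\pi^{-1}\rho\mathbf 1_S\,d^2z$.

On the boundary of a set, $ds$ is arclength, $\nu$ is the outer normal, and $\kappa$ is the curvature (positive for a disk). We write
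\[
\mathsf k:=\kappa+\tfrac12\partial_\nu\log\rho,\qquad \phi:=\phi_1,\qquad \sigma:=\sqrt\rho\,|\phi/\phi'| .
\]
We parametrize $\partial S$ by $\theta=\arg\phi$, and $(\log\rho)^{e}$ denotes the bounded harmonic extension of $\log\rho|_{\partial S}$ to $\C\setminus S$.

\medskip With $\Phi:=\frac12\mathrm{erfc}$ and $|\im u|<\pi$, the special functions that we need are
\begin{gather*}
\F(t,u):=\log\big(1+(e^u-1)\Phi(t)\big),\qquad \G(t,u):=\partial_t\F(t,u),\\
I_j(u):=\int_\R t^j\big(\F(t,u)-u\Phi(t)\big)dt,\qquad J(u):=\iint_{\R^2}\G(t,u)\G(t',u)\log|t-t'|\,dt\,dt'.
\end{gather*}
For a set $A$ with smooth boundary, put
\begin{align*}
\mathcal C_2(A,u)&:=\frac{I_0(u)}{\sqrt2\,\pi}\int_{S\cap\partial A}\sqrt\rho\,ds,\\
\mathcal C_3(A,u)&:=-\alpha u\mathbf 1_A(0)+\int_{S\cap\partial A}\Big(\frac u{8\pi}\partial_\nu\log\rho+\frac{I_1(u)}{3\pi}\,\mathsf k\Big)ds .
\end{align*}
Finally, let $\mathcal U:=\{u\in\C^p:\sum_j|\im u_j|<\pi\}$. On $\mathcal U$ the values of $\omega$ lie in an open half-plane through $0$, so $D_n(\omega)\neq0$. Logarithms are normalized to vanish at $u=0$.

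\begin{theorem}\label{thm1}
Assume (A1) and (A2), and let the sets be as follows.
\begin{itemize}
\item $A_1,\dots,A_m$ are fixed open sets with closures in $\inte S$. Their boundaries are $C^\infty$, pairwise disjoint, and avoid $0$.
\item $A_{m+1}$ is the interior of the curve $\log|\phi|=X(\arg\phi,n^{-1/2})$, where $X(\theta,\eps)=\eps X_1(\theta)+\eps^2X_2(\theta)+\cdots$ is a real $C^\infty$ function, periodic in $\theta$.
\item $A_{m+2},\dots,A_p$ are fixed Borel sets that contain a neighborhood of $S$.
\end{itemize}
There are holomorphic functions $C_1,C_2,\dots$ on $\mathcal U$ such that, for every $N\geq1$,
\begin{equation}\label{main1}
\log\E\Big[\prod_{j=1}^pe^{u_j\N(A_j)}\Big]=\sum_{j=1}^{N+2}C_j\,n^{\frac{3-j}2}+O(n^{-\frac N2}),\qquad\mbox{as }n\to+\infty,
\end{equation}
locally uniformly on $\mathcal U$. Each $C_j$ is a sum of functions of a single variable $u_i$. Put $v:=u_{m+1}$, $\s(\theta):=\sqrt2\,\sigma X_1$ and $g(\theta):=\F(-\s(\theta),v)-v$, and let $\hat g_d$ be the Fourier coefficients of $g$. Then
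\begin{align*}
C_1&=\sum_{j=1}^mu_j\mu(A_j)+\sum_{j=m+1}^pu_j,\\
C_2&=\sum_{j=1}^m\mathcal C_2(A_j,u_j)+\frac1{\sqrt2\,\pi}\int_{\partial S}\sqrt\rho\int_{-\infty}^{-\s}\big(\F(t,v)-v\big)dt\,ds,\\
C_3&=\sum_{j=1}^m\mathcal C_3(A_j,u_j)+\frac1{2\pi}\int_{\partial S}\Big(\frac\kappa2+\frac14\partial_\nu(\log\rho)^e+(\alpha-2\sigma^2X_2)|\phi'|\Big)g\,ds\\
&\quad-\frac1{2\pi}\int_{\partial S}\mathsf k\int_{-\infty}^{-\s}\Big(\frac{t^2+1}3+\s t+\s^2\Big)\G(t,v)\,dt\,ds+\frac12\sum_{d=1}^\infty d\,\hat g_d\hat g_{-d}.
\end{align*}
If $A_{m+1}$ is omitted, $\alpha=0$, and $Q$ is smooth with $\rho>0$ at $0$ as well, then (A2) is not needed.
\end{theorem}

\begin{remark}
Theorem 1.1 of \cite{Ch} is the case of $Q=|z|^{2b}$, centered disks, and $X=\frac1{2b}\log(1+\sqrt{2b}\,\s\eps)$ with $\s$ constant. Taking $N=2$ gives the error $O(n^{-1})$ anticipated in \cite[Remark 1.2]{Ch}. Our proof does use one formula from \cite{Ch}: we show that the bulk curvature term is universal, and then read off its coefficient from the radial case.
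\end{remark}

\begin{remark}
The forms $\sqrt\rho\,ds$ and $\mathsf k\,ds$ are the length and geodesic curvature elements of the metric $\rho|dz|^2$. For $Q=|z|^{2b}$ this metric is a flat cone, and $\int\mathsf k\,ds=2\pi b$ on every centered circle. This accounts for the observation in \cite{Ch} that $C_3$ does not depend on the radii. The last term of $C_3$ is of strong Szeg\H o type, and it vanishes when $\s$ is constant.
\end{remark}

We next let the curves cross the edge. Denote the points of $\partial S\cap\bigcup_j\partial A_j$ by $\z_1,\z_2,\dots$. If $\z_r\in\partial A_j$, put $v_r:=u_j$, and let $\gamma_r\in(0,\pi)$ be the interior angle of $A_j\cap S$ at $\z_r$. Set $\varsigma_r:=1$ if $\partial S$, run counterclockwise, enters $A_j$ at $\z_r$, and $\varsigma_r:=-1$ otherwise.

\begin{theorem}\label{thm2}
Assume (A1) and (A2). Let $A_1,\dots,A_p$ be fixed open sets which have $C^\infty$ boundary in a neighborhood of $S$. Suppose that these boundaries are pairwise disjoint there, avoid $0$, and are transversal to $\partial S$. Then for some $C>0$, as $n\to+\infty$ and locally uniformly on $\mathcal U$,
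\begin{multline}\label{main2}
\log\E\Big[\prod_{j=1}^pe^{u_j\N(A_j)}\Big]=n\sum_{j=1}^pu_j\mu(A_j)+\sqrt n\sum_{j=1}^p\mathcal C_2(A_j,u_j)\\
+\frac{\log n}{16\pi^2}\sum_rv_r^2+C_3^*+O\Big(\frac{(\log n)^C}{n^{1/4}}\Big),
\end{multline}
where
\begin{align*}
C_3^*&=\sum_{j=1}^p\Big[\mathcal C_3(A_j,u_j)+\frac{u_j}{8\pi}\int_{A_j\cap\partial S}\big(\partial_\nu(\log\rho)^e+4\alpha|\phi'|\big)ds\Big]\\
&\quad+\sum_r\Big[\frac{4I_1(v_r)+v_r}{8\pi}\cot\gamma_r+\frac{v_r^2\log\big(\sqrt2\,\sigma(\z_r)\sin\gamma_r\big)-J(v_r)}{8\pi^2}\Big]\\
&\quad-\frac1{4\pi^2}\sum_{r<r'}\varsigma_r\varsigma_{r'}v_rv_{r'}\log|\phi(\z_r)-\phi(\z_{r'})| .
\end{align*}
\end{theorem}

\begin{remark}
The term $\log\sin\gamma_r$ has a counterpart for the entanglement entropy in \cite[Appendix C]{ES}. The terms linear in $u$ are what the formula of \cite{AHM} for smooth test functions formally gives for an indicator. We do not claim that the error in \eqref{main2} is sharp. Corners, intersecting curves, tangencies with $\partial S$, and edges with several components are not treated.
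\end{remark}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] In Theorem \ref{thm1}, every cumulant of each $\N(A_j)$ has a complete expansion in powers of $n^{-1/2}$. Joint cumulants that involve two different sets are $O(n^{-N})$ for all $N$.
\item[(b)] In Theorem \ref{thm2} with $p=1$, and with $\gamma_{\rm E}$ denoting Euler's constant,
\begin{align*}
\mathrm{Var}[\N(A_1)]&=\frac{\sqrt n}{2\pi^{3/2}}\int_{S\cap\partial A_1}\sqrt\rho\,ds+\frac1{8\pi^2}\sum_r\Big(\log\big(4n\,\sigma(\z_r)^2\sin^2\gamma_r\big)+\gamma_{\rm E}\Big)\\
&\quad-\frac1{2\pi^2}\sum_{r<r'}\varsigma_r\varsigma_{r'}\log|\phi(\z_r)-\phi(\z_{r'})|+o(1).
\end{align*}
\item[(c)] In Theorem \ref{thm2}, for $i\neq j$,
\[
\mathrm{Cov}[\N(A_i),\N(A_j)]\to-\frac1{4\pi^2}\sum_{\z_r\in\partial A_i}\sum_{\z_{r'}\in\partial A_j}\varsigma_r\varsigma_{r'}\log|\phi(\z_r)-\phi(\z_{r'})| .
\]
Joint cumulants of order at least $3$ that involve two different sets tend to $0$.
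\end{itemize}
\end{corollary}
\begin{proof}
By Cauchy's formula, \eqref{main1} and \eqref{main2} can be differentiated at $u=0$. For (b), use $I_0''(0)=(2\pi)^{-1/2}$, $I_1''(0)=0$ and $J''(0)=-\gamma_{\rm E}-\log2$.
\end{proof}

\subsection*{Outline of the proofs.}
In \eqref{split} we write the logarithm of the determinant as the sum of the mean, a term localized on the curves, and a term localized at the edge. The second term is expanded using the Bergman kernel. Our construction of that kernel follows the idea of \cite{BBS}, and normal coordinates are used for the same purpose in \cite{Ap}. A curve that follows the edge affects only the last $\sqrt n(\log n)^4$ orthogonal polynomials. We construct these by adapting the quasipolynomials of Hedenmalm and Wennman \cite{HW} to discontinuous weights. For curves that cross the edge, we show that the matrix of $\omega$ near index $n$ is, after a change of basis, close to a Toeplitz matrix whose jumps are smoothed at scale $n^{-1/2}$. The strong Szeg\H o theorem then applies. The idea of comparing band matrices near index $n$ with Toeplitz matrices appears in \cite{BD}.

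\section{Proof of Theorem \ref{thm1}}

Throughout, $\eps:=n^{-1/2}$, $L:=\log n$ and $K:=\lceil L^4\sqrt n\rceil$, and the degrees $k$ satisfy $k=n+O(K)$. We write $\tO(x)$ for $O(xL^C)$ with some constant $C$. A quantity is \emph{negligible} if it is $O(n^{-N})$ for all $N$. The sign $\approx$ means that the difference is negligible, in norm in the case of operators. The Hilbert-Schmidt norm is $\|\cdot\|_2$. All estimates are locally uniform on $\mathcal U$.

\subsection{Reduction and localization}

Recall from \cite{ST,HW} that $\check Q_\tau$ is $C^1$ near $\partial S_\tau$, is harmonic outside $S_\tau$, and equals $\tau\log|z|^2+O(1)$ at infinity. Let $\mathcal Q_\tau$ be the bounded holomorphic function outside $S_\tau$ with real part $Q$ on $\partial S_\tau$ and with $\mathcal Q_\tau(\infty)\in\R$. By (A2) it extends to a fixed neighborhood of $\partial S$ and is smooth in $\tau$. The function
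\[
\V_\tau:=Q-\tau\log|\phi_\tau|^2-\re\mathcal Q_\tau
\]
equals $Q-\check Q_\tau$ outside $S_\tau$, vanishes to second order on $\partial S_\tau$, and satisfies $\Delta\V_\tau=4\rho$. Hence
\begin{equation}\label{V}
\V_\tau=2\rho\dist(z,\partial S_\tau)^2+O\big(\dist(z,\partial S_\tau)^3\big),\qquad\partial_\tau\V_\tau=-\log|\phi_\tau|^2 .
\end{equation}
The second identity holds because both sides are harmonic outside $S_\tau$, vanish on $\partial S_\tau$, and have the same growth. It follows that $\partial S_\tau$ moves outward with normal speed $|\phi'_\tau|/(2\rho)$.

Fix a small $\delta>0$ and put $U:=\inte S_{1+2\delta}$ and $U':=S_{1+\delta}$. Let $\D$ be a small disk centered at $0$, at positive distance from the curves. Norms and inner products refer to $L^2(U,w_0d^2z)$. Let $\Pi$ be the projection onto the subspace $\mathcal H$ of holomorphic functions. Let $P_k$ be the projection onto polynomials of degree $<k$, and set $P:=P_n$. Diagonal values such as $\Pi(z,z)$ are densities with respect to $d^2z$.

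The submean inequality on disks of radius $\eps$ and the maximum principle give
\begin{equation}\label{BW}
|q|^2w_0\le Cn|z|^{2\alpha}e^{-n(Q-\check Q_{k/n})}\|q\|^2\qquad\mbox{outside }\inte S_{k/n},\quad\deg q\le k .
\end{equation}
Restricting the integrals in \eqref{Dn} to $U$ therefore has a negligible effect on $\log(D_n(\omega)/D_n(1))$. From now on, $D_k(\omega)$ is the $k\times k$ determinant with weight $\omega w_0\mathbf 1_U$.

Choose $a\in\C$ with $\im a=\frac12\sum_j\im u_j$ and $\re a$ large. Then $\zeta:=1-e^{f-a}$ satisfies $|\zeta|\le\varrho$ for some $\varrho<1$. With $Z:=\Pi\zeta\Pi$, the series for the logarithm gives
\begin{equation}\label{split}
\log\frac{D_k(\omega)}{D_k(1)}=ka-\sum_{r\geq1}\frac{\tr(P_kZ)^r}r=\tr(P_kf)+\tr(P_kR)+E_k,
\end{equation}
where
\[
R:=-\sum_{r\geq2}\frac{Z^r-\Pi\zeta^r\Pi}r=\log(\Pi\omega\Pi)-\Pi f\Pi,\qquad E_k:=\sum_{r\ge2}\frac{\tr\big(P_kZ^r-(P_kZ)^r\big)}r .
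\]
In all these series, the terms with $r>L^2$ have a negligible sum.

\begin{lemma}\label{dbar}
Let $F$ be smooth, with $\dbar F$ supported at a fixed positive distance from $0$.
\begin{itemize}
\item[(a)] If $F$ has compact support in $U$, then $\dist(F,\mathcal H)\le C\|\dbar F\|$.
\item[(b)] If $F$ is defined on $\C$ and $\dbar F$ is supported in $S_{(k-2)/n}$, then there is a function $v$ such that $F-v$ is entire, $v=O(z^{k-1})$ at infinity, and $\|v\|\le C\|\dbar F\|$.
\end{itemize}
\end{lemma}
\begin{proof}
H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} states that if $\varphi$ is subharmonic on an open set, then $\dbar v=\dbar F$ has a solution there with $\int|v|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int|\dbar F|^2e^{-\varphi}$. Let $\alpha_-:=\max(-\alpha,0)<1$. For (a), take $\varphi=nQ+\alpha_-\log|z|^2$ on $U$. For (b), take $\varphi=n\check Q_{(k-2)/n}+\alpha_-\log|z|^2$ on $\C$. In that case $v$ is holomorphic near infinity, and finiteness of the integral forces its order there to be less than $k-1+\alpha_-$.
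\end{proof}

Near $z_0\in U'\setminus\D$, choose a unit vector $\nu$ and write $z=z_0+\eps\nu\xi/\sqrt{\rho(z_0)}$. Taylor's formula gives a zero-free holomorphic function $\mathsf g$ such that $w_0=|\mathsf g|^2e^{-|\xi|^2-W}$. Here $W\sim\sum_{j\ge1}\eps^jW_j(\xi)$, each $W_j$ is a polynomial, and
\[
W_1=\rho(z_0)^{-3/2}\re\big(\nu\,\partial\rho(z_0)\,\xi^2\bar\xi\big).
\]
Multiplication by $\eps\rho(z_0)^{-1/2}\mathsf g\,e^{-(|\xi|^2+W)/2}$ identifies our space locally with $L^2(d^2\xi)$, and kernels in the variable $\xi$ refer to this identification. Put $\Pi_0(\xi,\xi'):=\pi^{-1}e^{\xi\bar\xi'-|\xi|^2/2-|\xi'|^2/2}$.

\begin{lemma}\label{kernel}
Fix $c,C,N$. Uniformly in $z_0$ and for $|\xi|,|\xi'|\le L^C$,
\begin{equation}\label{Piexp}
\Pi(\xi,\xi')=\sum_{j<N}\eps^j\Pi_j(\xi,\xi')+\tO(\eps^N).
\end{equation}
Each $\Pi_j/\Pi_0$ is a universal polynomial in $\xi,\xi',\bar\xi,\bar\xi'$ and the coefficients of $W_1,\dots,W_j$, and $\Pi_1$ is linear in $W_1$. Moreover, $\Pi(\cdot,\xi')$ is within $\tO(\eps^N)$ in norm of a smooth function $F$ which is supported in $|\xi-\xi'|\le cL$ and for which $\|\dbar F\|$ is negligible.
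\end{lemma}
\begin{proof}
Put $\xi=\xi'+\eta$. After removing another holomorphic factor, the weight becomes $e^{-|\eta|^2-W(\xi'+\eta)}$. Let $\chi(\eta)$ be a radial cutoff, equal to $1$ for $|\eta|\le cL/2$ and supported in $|\eta|\le cL$. For a polynomial $q(\eta,\bar\eta)$, let $q^\flat$ be its projection onto the holomorphic polynomials in $L^2(e^{-|\eta|^2})$. If $G$ is holomorphic with norm $1$, then integration in polar coordinates gives
\[
\int\chi G\,\overline{(q-q^\flat)}\,e^{-|\eta|^2}d^2\eta\approx0,\qquad\frac1\pi\int\chi G\,e^{-|\eta|^2}d^2\eta\approx G(0).
\]
The formal identity $(e^{-W}\sum_j\eps^jk_j)^\flat=1/\pi$ determines holomorphic polynomials $k_j(\eta)$ recursively. The function $F:=\chi\sum_{j<N}\eps^jk_j$ then satisfies $\langle G,F\rangle=G(0)+\tO(\eps^N)\|G\|$ for all $G\in\mathcal H$. Since $\|\dbar F\|$ is negligible, Lemma \ref{dbar}(a) gives $\Pi F\approx F$. So $F$ is within $\tO(\eps^N)$ of the reproducing kernel in norm. The submean inequality on unit disks makes this estimate pointwise.
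\end{proof}

On the diagonal, \eqref{Piexp} is a complete expansion with smooth coefficients. Carrying the recursion to order $\eps^2$ gives the classical formula
\begin{equation}\label{diag}
\Pi(z,z)=\frac{n\rho}\pi+\frac{\Delta\log\rho}{8\pi}+O(\eps),\qquad z\in U'\setminus\D .
\end{equation}

\begin{lemma}\label{loc}
Let $\tau_\pm:=k/n\pm L\eps$.
\begin{itemize}
\item[(a)] We have $\mathbf 1_{U\setminus S_{\tau_+}}P_k\approx0$ and $\mathbf 1_{S_{\tau_-}}(\Pi-P_k)\approx0$. Also, $(\Pi-P_k)(z,z)\approx0$ uniformly on $S_{\tau_-}\setminus\D$.
\item[(b)] Suppose that $B\subset U'$ and $B'\subset U$ are at distance at least $L\eps$ and do not both meet $\D$. Then $\mathbf 1_{B'}\Pi\mathbf 1_B\approx0$.
\end{itemize}
\end{lemma}
\begin{proof}
The first claim in (a) follows from \eqref{V} and \eqref{BW}. Let $G\in\mathcal H$ be a unit vector orthogonal to the polynomials of degree $<k$, and let $z\in S_{\tau_-}\setminus\D$. If $c$ is small, the function $F$ that Lemma \ref{kernel} associates with $z$ is supported in $S_{(k-2)/n}$. By Lemma \ref{dbar}(b), $P_kF\approx F$. Hence $|G(z)|^2w_0(z)\approx0$ uniformly in $G$, which is the third claim. Now let $\chi\ge0$ be a fixed cutoff, equal to $1$ on $\D$ and supported in $\inte S$. Then $\|G\dbar\chi\|\approx0$, so $P_k(\chi G)\approx\chi G$ and $\langle\chi G,G\rangle\approx0$. This gives the second claim.

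In (b), Lemma \ref{kernel} handles $B\setminus\D$. For $B\cap\D$, the same lemma handles $B'\cap U'$ after taking adjoints. Finally, $\mathbf 1_{U\setminus U'}\Pi\mathbf 1_\D\approx\mathbf 1_{U\setminus U'}P\mathbf 1_\D\approx0$ by (a).
\end{proof}

\subsection{The contribution of the curves}

In this subsection the sets are as in Theorem \ref{thm2}. This includes the case where all of them lie in the bulk. Let $\Gamma$ be the union of the boundaries, and put
\[
\mathcal R:=\int_{S\setminus\D}R(z,z)\,d^2z .
\]
Near $z_0\in\partial A_j$ we use the \emph{normal coordinate} $\xi$. Its real part is $\sqrt{n\rho(z_0)}$ times the signed distance to $\partial A_j$, positive outside $A_j$. Its imaginary part is $\sqrt{n\rho(z_0)}$ times the arclength from $z_0$ to the foot point. The Jacobian is absorbed into the kernels. This coordinate differs from the affine one by a series in $\eps$ with polynomial coefficients, whose first term is linear in $\kappa/\sqrt\rho$. Thus \eqref{Piexp} keeps its form, with $\Pi_1$ now linear in
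\begin{equation}\label{three}
\rho^{-1/2}\kappa,\qquad\rho^{-1/2}\partial_\nu\log\rho,\qquad\rho^{-1/2}\partial_s\log\rho .
\end{equation}
In this coordinate, $\zeta$ is constant on each side of the line $\re\xi=0$.

\begin{lemma}\label{Rkernel}
If $B\subset S_{1+\delta/2}$ is at distance at least $3L\eps$ from $\Gamma$, then $R\mathbf 1_B\approx0$ and $\mathbf 1_BR\approx0$. The operator $R$ moves supports in $S_{1+\delta/2}\setminus\D$ by at most $2L^3\eps$, up to a negligible error. In the normal coordinate at $z_0\in S\cap\partial A_j$, and for $|\xi|,|\xi'|\le L^C$,
\begin{gather*}
R(\xi,\xi')=\sum_{l<N}\eps^lR_l(\xi,\xi')+\tO(\eps^N),\\
|R_l(\xi,\xi')|\le C(1+|\xi'|)^Ce^{-c|\xi-\xi'|-c(\re\xi')^2}.
\end{gather*}
The $R_l$ do not depend on $n$, and they depend on $u$ only through $u_j$. The kernel $R_0$ is universal, and $R_1$ is a universal linear combination of the quantities \eqref{three}.
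\end{lemma}
\begin{proof}
By telescoping,
\begin{equation}\label{words}
Z^r-\Pi\zeta^r\Pi=\sum_{i=1}^{r-1}\Pi(\zeta\Pi)^{r-i-1}\zeta\,[\Pi,\zeta^i]\,\Pi .
\end{equation}
The commutator only connects points at which $\zeta$ takes different values. Since we may take $r\le L^2$, Lemma \ref{loc}(b) gives the claims about supports. (For $\mathbf 1_BR$, take adjoints and conjugate $u$.) These estimates also hold pointwise away from $\D$, because $R=\Pi R\Pi$.

For the same reason, we may restrict all integrations in \eqref{words} to the disk $|\xi|\le2L^C$, where we assume $C\geq4$. On this disk the operators $\Pi_l$ have norm $\tO(1)$, and $\Pi$ and $\Pi_0$ are contractions. Insert \eqref{Piexp} and expand. The remainder is $\tO(\eps^N)$. The coefficient of $\eps^l$ is a sum of $O(r^{l+1})$ words, in each of which at most $l$ kernels differ from $\Pi_0$. We can now remove the restriction to the disk, since a path that leaves it has a step of length at least $L^2/2$, and the kernels have Gaussian decay.

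It remains to sum over $r$. A path from $\xi'$ must cross the line $\re\xi=0$ in order to contribute to $[\Pi_{l_1},\zeta^i]\Pi_{l_2}(\cdot,\xi')$. This function is therefore bounded by
\[
C\varrho^i(1+|\xi'|)^Ce^{-c|\xi-\xi'|^2-c(\re\xi')^2}.
\]
By Schur's test, $\Pi_0$ has norm $1+O(c)$ on $L^2(e^{c|\xi-\xi'|}d^2\xi)$. Each of the at most $l$ other kernels costs a factor $C(1+|\xi'|)^C$ and an arbitrarily small decrease of $c$. Choose $c$ so that $\varrho(1+O(c))<1$. Then the series over $r$ converges geometrically and gives $R_l$ with the stated bound. Finally, $R$ does not change when a constant is added to $f$, and near $z_0$ the function $f$ is a constant plus $u_j\mathbf 1_{A_j}$. So only $u_j$ enters.
\end{proof}

The model operator is diagonalized by the functions
\[
\varphi_T(\xi):=\pi^{-1/4}e^{-|\xi|^2/2-\xi^2/2+\sqrt2T\xi-T^2/2},\qquad|\varphi_T(\xi)|^2=\pi^{-1/2}e^{-(\sqrt2\re\xi-T)^2},\qquad T\in\R .
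\]
Indeed, Gaussian integration gives
\begin{equation}\label{Landau}
\Pi_0(\xi,\xi')=\frac1\pi\int_\R\varphi_T(\xi)\overline{\varphi_T(\xi')}\,dT,\qquad\Pi_0\big(\mathbf 1_{\re\xi<0}\,\varphi_T\big)=\Phi(T)\varphi_T .
\end{equation}
Thus $R_0$ multiplies $\varphi_T$ by $\F(T,u_j)-u_j\Phi(T)$, and
\begin{equation}\label{R0}
\int_\R R_0(x,x)\,dx=\frac{I_0(u_j)}{\sqrt2\,\pi},\qquad\int_\R xR_0(x,x)\,dx=\frac{I_1(u_j)}{2\pi}.
\end{equation}

\begin{lemma}\label{bulk}
If all the $A_j$ have closures in $\inte S$, then
\begin{equation}\label{bulkred}
\log\frac{D_k(\omega)}{D_k(1)}\approx\sum_ju_j\E[\N(A_j)]+\mathcal R,
\end{equation}
and $\mathcal R$ has a complete expansion in powers of $\eps$. In the general setting of Theorem \ref{thm2},
\begin{equation}\label{calR}
\mathcal R=\sum_j\Big[\sqrt n\,\mathcal C_2(A_j,u_j)+\frac{I_1(u_j)}{3\pi}\int_{S\cap\partial A_j}\mathsf k\,ds\Big]+\sum_r\frac{I_1(v_r)}{2\pi}\cot\gamma_r+\tO(\eps).
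\end{equation}
\end{lemma}
\begin{proof}
In the first case $\zeta$ is constant outside a compact subset of $\inte S$. Lemma \ref{loc}(a) then gives $[P_k,Z]\approx0$, and hence $E_k\approx0$. Together with Lemma \ref{Rkernel}, it also gives $\tr(P_kf)\approx\tr(Pf)$ and $\tr(P_kR)\approx\mathcal R$. So \eqref{bulkred} follows from \eqref{split}.

On the normal through $z_0\in\Gamma$, we have $R(z,z)d^2z=\sqrt{n\rho(z_0)}\,R(x,x)\,dx\,ds$ with $x=\re\xi$. In the bulk case, integrating the expansion of Lemma \ref{Rkernel} gives the complete expansion of $\mathcal R$. In general, the part of the parallel curve at height $x$ that lies in $S$ extends beyond the normal through $\z_r$ by the signed length $x\cot\gamma_r/\sqrt{n\rho(\z_r)}+\tO(\eps^2)$. By \eqref{R0}, this gives \eqref{calR}, except that the curvature integral appears in the form
\[
\int_{S\cap\partial A_j}\big(c_1\kappa+c_2\partial_\nu\log\rho+c_3\partial_s\log\rho\big)ds
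\]
with universal functions $c_i(u_j)$.

Reflecting $Q$ and the sets in the real axis transposes $\Pi$ and $R$. This preserves the diagonal of $R$ and reverses $\partial_s$, so $c_3=0$. To find $c_1$ and $c_2$, take $Q=|z|^{2b}$ and a centered disk $A$ in the bulk. The integral above is then $2\pi c_1+4\pi(b-1)c_2$. By \eqref{bulkred}, it is the constant term of $\log\E[e^{u(\N(A)-\E[\N(A)])}]$. According to \cite[Theorem 1.1 and Corollary 1.6(a)]{Ch}, for real $u$ that constant term is
\[
b\Big[4\int_0^\infty t\big(\F(t,u)-\F(t,-u)\big)dt+\int_\R\G(t,u)\frac{5t^2-1}3dt-\frac u2\Big]=\frac{2b}3I_1(u).
\]
The last equality follows from $\F(t,-u)=\F(-t,u)-u$, from $\int_0^\infty t\Phi(t)dt=\frac18$, and from an integration by parts. Since $b>0$ is arbitrary, $c_1=2c_2=I_1/(3\pi)$. By analyticity this holds for $|\im u|<\pi$.
\end{proof}

\subsection{The contribution of the edge}

Let $\tau=k/n$. Let $H_\tau$ be the holomorphic function outside $S_\tau$, bounded and bounded away from $0$, such that $H_\tau(\infty)>0$ and
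\[
|H_\tau|^2|z|^{2\alpha}=(2\pi^3)^{-1/2}\sqrt\rho\,|\phi_\tau'|\qquad\mbox{on }\partial S_\tau .
\]
It extends across $\partial S$, as $\mathcal Q_\tau$ does. Define
\[
F_k:=n^{1/4}H_\tau\phi_\tau^ke^{n\mathcal Q_\tau/2},\qquad\mbox{so that}\qquad|F_k|^2w_0=\sqrt n\,|H_\tau|^2|z|^{2\alpha}e^{-n\V_\tau}.
\]
In the coordinates $\log\phi_\tau=\eps t+i\theta$, write $|F_k|^2w_0\,d^2z=\frac1{2\pi}\mathsf p(t,\theta)\,dt\,d\theta$. By \eqref{V}, for $|t|\le2L$,
\begin{equation}\label{p}
\mathsf p\sim\sqrt{2/\pi}\,\sigma_\tau e^{-2\sigma_\tau^2t^2}\Big(1+\sum_{j\ge1}\eps^j\mathsf p_j\Big),\qquad\sigma_\tau(\theta):=\frac{\sqrt\rho}{|\phi'_\tau|}\bigg|_{\partial S_\tau}.
\end{equation}
Here $\mathsf p_j$ is a polynomial in $t$ with the parity of $j$, and its coefficients are smooth in $(\theta,\tau)$.

Let $\omega$ be as in Theorem \ref{thm1}, divided by $e^{u_{m+2}+\dots+u_p}$, so that $\omega=e^{v\mathbf 1_{A_{m+1}}}$ near $\partial S$. Let $\chi_0$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, and put
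\[
M_j(\theta):=\int t^j\,\omega\,\mathsf p\,\chi_0(t/L)\,dt,\qquad\mathsf h_k(\omega):=\frac{D_{k+1}(\omega)}{D_k(\omega)} .
\]
Let $\chi$ be equal to $\chi_0(t/L)$ inside $S_\tau$ and to $1$ outside. We denote by $e_l$ the orthonormal polynomial of degree $n+l$ for the weight $w_0\mathbf 1_U$, and by $|\partial_\theta|$ the operator $e^{id\theta}\mapsto|d|e^{id\theta}$.

\begin{lemma}\label{OP}
There are smooth functions $\Lambda_j$ on $\R$ such that, for all $N$,
\begin{equation}\label{hk}
\log\frac{\mathsf h_k(\omega)}{\mathsf h_k(1)}=\sum_{j<N}\eps^j\Lambda_j\big(\eps(k-n)\big)+\tO(\eps^N).
\end{equation}
The functions $\Lambda_j(x)-v\delta_{j0}\mathbf 1_{x<0}$ and all their derivatives have Gaussian decay as $|x|\to\infty$. Moreover,
\begin{equation}\label{hk2}
\log\frac{\mathsf h_k(\omega)}{\mathsf h_k(1)}=\frac1{2\pi}\int_0^{2\pi}\Big(\log M_0+\eps\frac{M_1}{M_0}|\partial_\theta|\log M_0\Big)d\theta+\tO(\eps^2).
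\end{equation}
Finally, $e_{k-n}=\chi F_k\,(1+\tO(\eps^2))$ up to a function of negligible norm.
\end{lemma}
\begin{proof}
We look for a polynomial $B$ in $1/\phi_\tau$, with $B(\infty)=1$, such that $\chi BF_k$ is almost orthogonal to the polynomials of degree $<k$. The function $B$ and its derivatives will be $\tO(1)$ for $t\ge-2L$.

\emph{Reduction to the circle.} Let $q$ be a polynomial of degree at most $k$, with $\|q\|=1$. Then $G:=q/F_k$ is holomorphic for $t\ge-2L$, including at infinity. By Cauchy-Schwarz and \eqref{V},
\[
\langle\omega\chi BF_k,q\rangle\approx\frac1{2\pi}\iint\bar G\,\Psi\,dt\,d\theta,\qquad\Psi:=B\,\omega\,\mathsf p\,\chi_0(t/L).
\]
Expand $\bar G$ in $t$ to order $N$ with integral remainder. Use $\partial_t\bar G=i\eps\partial_\theta\bar G$, and integrate by parts in $\theta$. The remainder becomes
\[
\frac{\eps^N}{2\pi}\iint\bar G\,(-i\partial_\theta)^N\Psi_N\,dt\,d\theta,\qquad\Psi_N(t,\theta):=\pm\int_t^{\pm\infty}\frac{(t'-t)^{N-1}}{(N-1)!}\Psi(t',\theta)\,dt',
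\]
where the sign $\pm$ is chosen so that $\pm t>0$ (up to an overall sign, which plays no role). The function $\omega$ jumps along a graph $t=Y(\theta)$, and all derivatives of $Y$ are $\tO(1)$. The factor $(t'-t)^{N-1}$ ensures that $N$ derivatives in $\theta$ produce no delta function. Since the Gaussian in \eqref{p} decreases in $|t|$, we get $\partial_\theta^N\Psi_N=\tO(1)\,\mathsf p$. As $\iint|G|^2\mathsf p\le2\pi$, the remainder is $\tO(\eps^N)$.

Now expand $B$ in $t$ as well, using $\partial_tB=-i\eps\partial_\theta B$. By \eqref{BW}, $|G|\le Cn^{1/4}$ at $t=0$. Hence
\begin{equation}\label{circle}
\langle\omega\chi BF_k,q\rangle=\frac1{2\pi}\int_{t=0}\bar G\,\mathcal LB\,d\theta+\tO(\eps^{N-1}),\qquad\mathcal LB:=\sum_{i+j<N}\frac{(-\sqrt{-1}\,\eps)^{i+j}}{i!\,j!}\partial_\theta^i\big(M_{i+j}\partial_\theta^jB\big).
\end{equation}

\emph{Solution on the circle.} Put $x:=\eps(k-n)$, so that $\tau=1+\eps x$. The function $Y$ equals $X_1-x/(2\sigma^2)$ plus a series in $\eps$ whose coefficients are polynomials in $x$. By \eqref{p}, each $M_j$ therefore has an expansion in $\eps$ with remainders $\tO(\eps^N)$, and the expansion can be differentiated in $\theta$. Its coefficients are smooth in $(\theta,x)$, with derivatives of polynomial growth. As $x\to+\infty$ they agree with the coefficients for $\omega=1$, and as $x\to-\infty$ with the coefficients for $\omega=e^v$. In both cases the error and its derivatives have Gaussian decay.

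The leading coefficient of $M_0$ is $\mathsf a:=\exp\F(x/(\sqrt2\sigma)-\s,v)$. Its logarithm has $\theta$-derivatives that are bounded uniformly in $x$. Split this logarithm into its mean, its positive modes and its negative modes, to get $\mathsf a=\eta_0\mathsf a_+\mathsf a_-$. We want
\[
B\in1+\overline{\rm span}\{e^{-id\theta}\}_{d\ge1},\qquad\mathcal LB\in\eta+\overline{\rm span}\{e^{id\theta}\}_{d\ge1}
\]
for some constant $\eta$, up to $\tO(\eps^N)$. Write $B=\sum\eps^jB_j$ and $\eta=\sum\eps^j\eta_j$, and take $B_0=1/\mathsf a_-$. At order $j$, the function $\mathsf aB_j+G_j$ must have no negative modes, where $G_j$ is already known. This is achieved by taking $-\eta_0\mathsf a_-B_j$ to be the negative-mode part of $G_j/\mathsf a_+$. The mean of $\mathsf aB_j+G_j$ is then $\eta_j$. These operations preserve smoothness, polynomial growth, and the Gaussian closeness to the constant cases. We truncate the Fourier series of $B$ at frequency $n^{1/4}$. This causes a negligible error and gives a polynomial in $1/\phi_\tau$ with the required bounds.

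\emph{Conclusion.} By Lemma \ref{dbar}(b), $\chi BF_k$ is within a negligible distance of a polynomial $q_*$ of degree $k$ that has the same leading coefficient $c_k$ as $F_k$. By \eqref{circle},
\[
\langle\omega q_*,q\rangle=\eta\,\overline{G(\infty)}+\tO(\eps^{N-1}).
\]
Since $|\langle\omega q,q\rangle|\ge(1-\varrho)|e^a|\|q\|^2$, the exact orthogonal polynomial for $\omega w_0$ with leading coefficient $c_k$ is within $\tO(\eps^{N-1})$ of $q_*$. Taking $q$ proportional to $q_*$ gives $|c_k|^2\mathsf h_k(\omega)=\eta+\tO(\eps^{N-1})$. As $N$ is arbitrary, this proves \eqref{hk}.

For $\omega=1$, parity in \eqref{p} gives $M_0=1+O(\eps^2)$ and $M_1=O(\eps)$. So $B$ and $\eta$ are both $1+\tO(\eps^2)$, which proves the last claim. For \eqref{hk2}, factor $M_0=\eta'\mathsf a'_+\mathsf a'_-$ in the same way as $\mathsf a$. Then $B=1/\mathsf a'_-+\tO(\eps)$, and $\eta$ is the mean of $\mathcal LB/\mathsf a'_+$ up to $\tO(\eps^2)$. Inserting
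\[
\mathcal LB=M_0B-i\eps\big(M_1\partial_\theta B+\partial_\theta(M_1B)\big)+\tO(\eps^2)
\]
and integrating by parts gives \eqref{hk2}.
\end{proof}

To compute the constants, we pass to the fixed coordinates $\log\phi=x+i\theta$. From now on $\sigma=\sigma(\theta)$ is evaluated on $\partial S$, and
\[
\lambda:=\sqrt{2n}\,\sigma,\qquad y:=\lambda x,\qquad T:=\frac{k-n}\lambda,\qquad\varkappa:=\partial_x\log\big(\sqrt\rho\,|\phi/\phi'|\big)\big|_{x=0}.
\]
Note that $\varkappa\,d\theta=\mathsf k\,ds$.

\begin{lemma}\label{density}
For $|y|\le L^C$ we have $|F_k|^2w_0\,d^2z=\frac1{2\pi}\mathsf q_k\,dy\,d\theta$, where
\begin{gather}
\mathsf q_k=\pi^{-1/2}e^{-(y-T)^2}\big(1+\lambda^{-1}\Delta_1+\tO(\eps^2)\big),\label{q}\\
\Delta_1=(\beta_1+\beta_2T^2)(y-T)+(\varkappa+\beta_2)T-\tfrac23\varkappa(y^3-T^3).\nonumber
\end{gather}
Here $\beta_2(\theta)$ is smooth, and $\beta_1=\varkappa+2\alpha+1+\frac12\partial_x\big((\log\rho)^e-\log\rho\big)\big|_{x=0}$.
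\end{lemma}
\begin{proof}
Put $x_\tau:=(\tau-1)/(2\sigma^2)$ and $\beta_2:=2\sigma^2\partial_x\partial_\tau\log|\phi_\tau|$, evaluated at $x=0$, $\tau=1$. The curve $\partial S_\tau$ is given by $x=x_\tau+O(x_\tau^2)$. The equation $\Delta\V_1=4\rho$ gives $\V_1=2\sigma^2(x^2+\frac23\varkappa x^3)+O(x^4)$. Now integrate the second identity of \eqref{V} in $\tau$. The coefficient of $x_\tau^3$ is fixed by the vanishing of $\V_\tau$ on $\partial S_\tau$, and we get
\[
\frac{\V_\tau}{2\sigma^2}=(x-x_\tau)^2+\frac23\varkappa(x^3-x_\tau^3)-\beta_2x_\tau^2(x-x_\tau)+O(x^4+x_\tau^4).
\]
The amplitude $\mathsf b:=|H_\tau|^2|z|^{2\alpha}|\phi/\phi'|^2$ is explicit on $\partial S_\tau$, where its logarithm is $\log(\sigma/\sqrt{2\pi^3})+(\varkappa+\beta_2)x_\tau+O(x_\tau^2)$. At $\tau=1$, the function $\log\mathsf b-\log|\phi/\phi'|-\frac12(\log\rho)^e$ is harmonic outside $S$, is constant on $\partial S$, and grows like $(2\alpha+1)x$. So it equals $(2\alpha+1)x$ plus a constant, and hence $\partial_x\log\mathsf b=\beta_1$ at $x=0$. Substituting $x=y/\lambda$ and $x_\tau=T/\lambda$ gives \eqref{q}.
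\end{proof}

Let $\mathsf m_k(\theta):=\int\mathsf q_k\,dy$ and $\langle\omega\rangle_k:=\mathsf m_k^{-1}\int\omega\,\mathsf q_k\,dy$, where the integrals are over $|y|\le L^5$.

\begin{lemma}\label{sum}
Uniformly in $\theta$,
\begin{multline}\label{sumtheta}
\sum_{k=n-K}^{n-1}\mathsf m_k\big(\log\langle\omega\rangle_k-v\big)=\lambda\int_{-\infty}^{-\s}\big(\F(t,v)-v\big)dt+\Big(\frac{\beta_1-1}2-2\sigma^2X_2\Big)g\\
-\varkappa\int_{-\infty}^{-\s}\Big(\frac{t^2+1}3+\s t+\s^2\Big)\G(t,v)\,dt+\tO(\eps).
\end{multline}
Moreover, $\sum_{k=n-K}^{n-1}\big(\log\frac{\mathsf h_k(\omega)}{\mathsf h_k(1)}-v\big)$ has a complete expansion in powers of $\eps$. Up to $\tO(\eps)$, it equals the mean of \eqref{sumtheta} over $\theta$, plus $\frac12\sum_{d\geq1}d\,\hat g_d\hat g_{-d}$.
\end{lemma}
\begin{proof}
The jump of $\omega$ is at $y=\s+2\sigma^2X_2/\lambda+O(\eps^2)$. Put $t:=T-\s$. The weight $e^{v\mathbf 1_{y<\s}}\pi^{-1/2}e^{-(y-T)^2}$ has total mass $e^{\F(t,v)}$. After normalization, the first three moments of $y-T$ under this weight are
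\[
\tfrac12\G,\qquad\tfrac12-\tfrac t2\G,\qquad\tfrac{t^2+1}2\G .
\]
By \eqref{q}, $\mathsf m_k=1+\beta_2T/\lambda+\tO(\eps^2)$. The $k$th summand in \eqref{sumtheta} is therefore
\[
\F-v+\frac1\lambda\Big[\frac{\beta_2}2\partial_T\big(T^2(\F-v)\big)+\Big(\frac{\beta_1}2-2\sigma^2X_2-\varkappa\Big(\frac{t^2+1}3+\s T\Big)\Big)\G\Big]+\tO(\eps^2).
\]
The Euler-Maclaurin formula replaces the sum by $\lambda\int_{-\infty}^0dT$, minus half the value at $T=0$. The term with $\beta_2$ integrates to zero, and \eqref{sumtheta} follows.

The complete expansion follows from \eqref{hk} and the Euler-Maclaurin formula. For its first terms we use \eqref{hk2}. In the strip $|t|\le2L$ around $\partial S_\tau$, the level lines of $\arg\phi_\tau$ and $\arg\phi$ through a point of $\partial S_\tau$ stay within $\tO(\eps^2)$ of each other. The ratio of the two angular differentials varies by $\tO(\eps^2)$ along them. The first term of \eqref{hk2} is thus $\frac1{2\pi}\int\mathsf m_k\log\langle\omega\rangle_k\,d\theta+\tO(\eps^2)$. Next, put $g_k(\theta):=\F(T-\s,v)$, regarded as a function of a continuous variable $k$. Then $\log M_0=g_k+\tO(\eps)$ and $\eps M_1/M_0=\frac12\partial_kg_k+\tO(\eps^2)$. So the second term of \eqref{hk2} is
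\[
\partial_k\Big(\frac1{8\pi}\int g_k|\partial_\theta|g_k\,d\theta\Big)+\tO(\eps^2).
\]
Its sum over $k$ is $\frac12\sum_{d\ge1}d\,\hat g_d\hat g_{-d}+\tO(\eps)$.
\end{proof}

\begin{lemma}\label{mean}
Let $A$ be one of the sets in Theorem \ref{thm2}. Then
\begin{multline*}
\E[\N(A)]=n\mu(A)-\alpha\mathbf 1_A(0)+\frac1{8\pi}\int_{S\cap\partial A}\partial_\nu\log\rho\,ds\\
+\frac1{8\pi}\int_{A\cap\partial S}\big(\partial_\nu(\log\rho)^e+4\alpha|\phi'|\big)ds+\frac1{8\pi}\sum_{\z_r\in\partial A}\cot\gamma_r+\tO(\eps).
\end{multline*}
If $\partial A$ does not meet $\partial S$, then $\E[\N(A)]$ has a complete expansion in powers of $\eps$.
\end{lemma}
\begin{proof}
Both claims are invariant under passing to the complement, because $\N(A)+\N(\C\setminus A)=n$, $\int_{\partial S}\partial_\nu(\log\rho)^eds=0$ and $\int_{\partial S}|\phi'|ds=2\pi$. So we may assume that $A\cap\D=\emptyset$. By Lemma \ref{loc}(a),
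\[
\E[\N(A)]\approx\int_{A\cap S}\Pi(z,z)\,d^2z+\int_{A\cap U}\mathcal D\,d^2z,\qquad\mathcal D:=\sum_{|l|\le K}(\mathbf 1_{l<0}-\mathbf 1_S)|e_l|^2w_0 .
\]
The first integral has a complete expansion. The function $\mathcal D$ is concentrated near $\partial S$. Also, $\int_S|e_{k-n}|^2w_0$ is the derivative of \eqref{hk} at $v=0$, in the case $\omega=e^{v\mathbf 1_S}$. So $\int_U\mathcal D$ has a complete expansion too. This proves the second claim.

By Lemma \ref{OP}, we may replace $|e_{k-n}|^2w_0\,d^2z$ by $\frac1{2\pi}\mathsf q_k\,dy\,d\theta$. Differentiating \eqref{sumtheta} at $v=0$, with $X=0$, gives
\[
\sum_{k=n-K}^{n-1}\int_{y>0}\mathsf q_k\,dy=\frac\lambda{2\sqrt\pi}+\frac{\beta_1-1-\varkappa}4+\tO(\eps).
\]
The map $(y,T)\mapsto(-y,-T)$ changes the sign of $\Delta_1$, and the Euler-Maclaurin endpoint term changes sign as well. Hence $\sum_{k=n}^{n+K}\int_{y<0}\mathsf q_k\,dy$ is given by the same expression with the opposite constant term. The lines of constant $\theta$ through $A\cap\partial S$ thus contribute
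\[
\int_{A\cap\partial S}\frac{\beta_1-1-\varkappa}{4\pi}\,d\theta=\frac1{8\pi}\int_{A\cap\partial S}\big(\partial_\nu(\log\rho)^e-\partial_\nu\log\rho+4\alpha|\phi'|\big)ds
\]
to $\int_A\mathcal D$. Near $\z_r$, the set $A$ exceeds the union of these lines by a wedge. At height $y$, this wedge has signed angular width $y\cot\gamma_r/\lambda+\tO(\eps^2)$. By \eqref{q},
\[
\mathcal D\,d^2z=\Big(\frac\lambda{2\pi}\big(\Phi(y)-\mathbf 1_{y<0}\big)+\tO(1)\Big)dy\,d\theta ,
\]
so the wedge contributes $\frac1{8\pi}\cot\gamma_r+\tO(\eps)$. It remains to insert \eqref{diag} and apply Green's formula on $A\cap S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The sets $A_{m+2},\dots,A_p$ contain $U$ if $\delta$ is small. They contribute $n(u_{m+2}+\dots+u_p)$, and we remove them. Write
\[
\log\frac{D_n(\omega)}{D_n(1)}=\log\frac{D_{n-K}(\omega)}{D_{n-K}(1)}+\sum_{k=n-K}^{n-1}\log\frac{\mathsf h_k(\omega)}{\mathsf h_k(1)} .
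\]
By Lemma \ref{loc}(a), $\mathbf 1_{A_{m+1}}P_{n-K}\approx P_{n-K}$. Up to a negligible error, the first term on the right is therefore $(n-K)v$ plus the right-hand side of \eqref{bulkred} for $A_1,\dots,A_m$. Lemmas \ref{bulk}, \ref{sum} and \ref{mean} now give a complete expansion, in which each contribution depends on a single $u_j$. Expanding one order further removes the powers of $L$ from the error. The coefficients are holomorphic by local uniformity. The stated values of $C_1,C_2,C_3$ follow from the same lemmas and from the identities
\[
\lambda\,d\theta=\sqrt{2n\rho}\,ds,\qquad\varkappa\,d\theta=\mathsf k\,ds,\qquad\frac{\beta_1-1}2\,d\theta=\Big(\frac\kappa2+\frac14\partial_\nu(\log\rho)^e+\alpha|\phi'|\Big)ds .
\]

For the last assertion, take $\D=\emptyset$, and let $U'\Subset U$ be small neighborhoods of $S$. The bound \eqref{BW} for $k=n$ does not use (A2), and neither does Lemma \ref{kernel}. The proof of Lemma \ref{dbar}(b) for $k=n$ works with $\varphi=(n-2)\check Q_1$ whenever $\dbar F$ is supported in $S$. Hence $P$ is negligible outside any neighborhood of $S$, and $(\Pi-P)(z,z)\approx0$ on compact subsets of $\inte S$. This is all that the proofs of Lemma \ref{Rkernel} and of \eqref{bulkred} require for $k=n$. In this case $\E[\N(A_j)]\approx\int_{A_j}\Pi(z,z)\,d^2z$, which is expanded by Lemma \ref{kernel} and \eqref{diag}.
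\end{proof}

\section{Proof of Theorem \ref{thm2}}

We use \eqref{split} with $k=n$. The first term is given by Lemma \ref{mean}. The next two lemmas treat the other two terms. We put $\theta_r:=\arg\phi(\z_r)$.

\begin{lemma}\label{PR}
We have $\tr(PR)=\mathcal R+\tO(\eps)$.
\end{lemma}
\begin{proof}
By Lemmas \ref{loc}(a) and \ref{Rkernel},
\[
\tr(PR)-\mathcal R\approx\sum_{|l|\le K}\big\langle Re_l,(\mathbf 1_{l<0}-\mathbf 1_S)e_l\big\rangle .
\]
The operator $R$ is concentrated near $\Gamma$, and $e_l$ is concentrated near $\partial S$. So only the disks of radius $L^5\eps$ around the points $\z_r$ contribute. In such a disk we use the affine coordinate $\xi$, with $\nu$ the outer normal of $S$. The kernel of $R$ is then $R_0'+\tO(\eps)$, where $R_0'$ is $R_0$ rotated onto the tangent line of $\Gamma$.

Let $T=l/\lambda(\theta_r)$. By \eqref{q}, the ratio $F_{n+l}/\varphi_T$ has modulus $(\pi\lambda)^{-1/2}(1+\tO(\eps))$ on the disk of twice the radius. This ratio is holomorphic up to a factor $1+\tO(\eps)$. By the Borel-Carath\'eodory inequality, it is constant up to such a factor. The disk thus contributes
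\[
\frac1{\pi\lambda}\big\langle R_0'\varphi_T,(\mathbf 1_{l<0}-\mathbf 1_{\re\xi<0})\varphi_T\big\rangle+\tO(\eps^2)=\frac{\mathbf 1_{l<0}-\Phi(T)}{\pi\lambda}\langle R_0'\varphi_T,\varphi_T\rangle+\tO(\eps^2).
\]
Here we used $R_0'=\Pi_0R_0'$ and \eqref{Landau}. The integrals are over $\C$, and they converge by transversality and Lemma \ref{Rkernel}.

The magnetic translations $G(\xi)\mapsto e^{i\im(\xi\bar c)}G(\xi-c)$, with $c$ on the tangent line of $\Gamma$, commute with $R_0'$. Up to phases, they act transitively on the functions $\varphi_T$. So $\langle R_0'\varphi_T,\varphi_T\rangle$ does not depend on $T$. Since $\Phi(T)+\Phi(-T)=1$, the main terms for $l$ and $-l$ cancel. The term $l=0$ is $O(\eps)$.
\end{proof}

\begin{lemma}\label{E}
With $\lambda_r:=\lambda(\theta_r)\sin\gamma_r$,
\[
E_n=\frac1{8\pi^2}\sum_r\big(v_r^2\log\lambda_r-J(v_r)\big)-\frac1{4\pi^2}\sum_{r<r'}\varsigma_r\varsigma_{r'}v_rv_{r'}\log|e^{i\theta_r}-e^{i\theta_{r'}}|+\tO(\eps^{1/2}).
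\]
\end{lemma}
\begin{proof}
\emph{Step 1: reduction to a finite block.} Put $P^\perp:=\Pi-P$. Insert $P+P^\perp$ between the factors of $Z^\ell$, and record the first run of $P^\perp$'s. This gives
\begin{equation}\label{El}
\mathsf E_\ell(Z):=\tr\big(PZ^\ell-(PZ)^\ell\big)=\sum_{i,j\ge1,\ i+j\le\ell}\tr\big[(PZ)^i(P^\perp Z)^jPZ^{\ell-i-j}\big].
\end{equation}
Each word contains a factor $PZP^\perp$ and a separate factor $P^\perp ZP$. Let $K_0:=\lceil2L\sqrt n\rceil$. By Lemma \ref{loc}(a), $(\Pi-P_{k+K_0})ZP_k\approx0$, and the same holds for $Z^*$. So each factor $Z$ changes the degree by at most $K_0$, up to a negligible error. For $\ell\le L^2$, we may therefore replace $Z$ in \eqref{El} by its compression $Z_K$ to the span of the $e_l$ with $|l|\le K$. In the rest of the proof, $j$ and $k$ are indices in $[-K,K]$, and $P$ is the projection onto the negative indices.

\emph{Step 2: the basis.} The second identity in \eqref{V} gives $\partial_\tau(\tau\log\phi_\tau+\mathcal Q_\tau/2)=\log\phi_\tau$. Hence, for $|y|\le L^5$,
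\[
\arg F_{n+k}-\arg F_n=k\theta+\vartheta_0(\theta)k^2/n+\tO(\eps),\qquad\vartheta_0:=\tfrac12\partial_\tau\arg\phi_\tau\big|_{\tau=1,\,x=0}.
\]
We remove the common phase $\arg F_n$ and pass unitarily to $L^2(dy\,d\theta)$. By Lemmas \ref{OP} and \ref{density}, $e_k$ is then within $\tO(\eps)$ in norm of
\[
\psi_k:=(2\pi)^{-1/2}\pi^{-1/4}\,e^{ik\theta+i\vartheta_0k^2/n}\,e^{-(y-k/\lambda)^2/2}.
\]
Near $\z_r$, the curve $\Gamma$ is given by $\theta=\theta_r+c_ry/\lambda(\theta_r)+\tO(\eps^2)$, with $c_r=\pm\cot\gamma_r$. Choose a smooth real periodic function $\vartheta$ such that
\begin{equation}\label{gauge}
\vartheta(\theta_r)+\vartheta_0(\theta_r)+\frac{c_r}{4\sigma(\theta_r)^2}=0\qquad\mbox{for all }r .
\end{equation}
Define
\[
\eta_k(\theta):=\exp\big(i\chi_0(3k/K)\,\vartheta(\theta)k^2/n\big),\qquad\tilde\psi_k:=\eta_k\psi_k .
\]

\emph{Step 3: matrix elements.} Let $d=j-k$ and $\Theta_k:=(\vartheta_0+\chi_0(3k/K)\vartheta)k^2/n$. Then
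\[
\langle\zeta\tilde\psi_k,\tilde\psi_j\rangle=\frac1{2\pi}\iint\zeta\,e^{-id\theta}G_{jk}\,dy\,d\theta,\qquad G_{jk}:=\pi^{-1/2}e^{i(\Theta_k-\Theta_j)-\frac{d^2}{4\lambda^2}}\,e^{-(y-\frac{j+k}{2\lambda})^2}.
\]
Let $\zeta_0(\theta)$ be the restriction of $\zeta$ to $\partial S$, and let $J_r$ be its jump at $\theta_r$. For $d=0$, the matrix element is the mean of $\zeta_0$, up to $\tO(\eps)$.

For $d\ne0$, integrate by parts in $\theta$. In the term that contains $\partial_\theta G_{jk}$, replacing $\zeta$ by $\zeta_0$ costs $\tO(\eps/|d|)$. The integral over $y$ then gives $\partial_\theta\exp(i(\Theta_k-\Theta_j)-d^2/(4\lambda^2))$, whose $C^1$ norm is $\tO(|d|\eps)$. A second integration by parts shows that this whole term is $\tO(\eps/|d|)$. In the boundary terms, we linearize $\Gamma$ and freeze $G_{jk}$ at $\theta_r$, at the same cost. The remaining integral is Gaussian, and $1+c_r^2=\sin^{-2}\gamma_r$. We obtain
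\begin{equation}\label{entries}
\langle\zeta\tilde\psi_k,\tilde\psi_j\rangle=\frac1{2\pi id}\sum_rJ_r\,e^{-id\theta_r-\frac{d^2}{4\lambda_r^2}}\,e^{i\Theta_k(\theta_r)-i\Theta_j(\theta_r)+\frac{ic_r(k^2-j^2)}{4n\sigma(\theta_r)^2}}+\tO\Big(\frac\eps{|d|}\Big).
\end{equation}
The error terms form a matrix of Hilbert-Schmidt norm $\tO(\eps\sqrt K)=\tO(\eps^{1/2})$. By \eqref{gauge}, the last exponential equals $1$ when $|j|,|k|\le K/3$.

Let $\tilde\zeta(\theta)$ have the same mean as $\zeta_0$, and Fourier coefficients $\frac1{2\pi id}\sum_rJ_re^{-id\theta_r-d^2/(4\lambda_r^2)}$ for $d\neq0$. Up to a negligible error, $\tilde\zeta$ is $\zeta_0$ with its $r$th step replaced by the profile $\Phi(\pm\lambda_r(\theta-\theta_r))$. In particular $|\tilde\zeta|\le\varrho+o(1)$. Let $Z'$ be the Toeplitz matrix of $\tilde\zeta$ on $\ell^2(\mathbb Z)$. Its entries with $|d|>K_0$ have a negligible sum. By \eqref{entries}, the matrix $(\langle\zeta\tilde\psi_k,\tilde\psi_j\rangle)$ agrees with $Z'$, up to $\tO(\eps^{1/2})$ in Hilbert-Schmidt norm, in two places:
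\begin{equation}\label{places}
\mbox{on the rows }|j|\le K/4,\qquad\mbox{and on the two off-diagonal blocks defined by }P .
\end{equation}
These off-diagonal blocks have Hilbert-Schmidt norm $O(\sqrt L)$.

\emph{Step 4: change of basis.} Let $\mathsf U_{jk}$ be the $(j-k)$th Fourier coefficient of $\eta_k$. For every $N$,
\begin{equation}\label{U}
\mathsf U_{jk}=\delta_{jk}+\tO\big(n^{-1}k^2(1+|j-k|)^{-N}\big),
\end{equation}
and $\eta_k=1$ for $|k|\ge2K/3$. Since $\|e^{i(j-k)\theta}\psi_k-\psi_j\|=\tO(|j-k|\eps)$, it follows that
\[
\Big\|\tilde\psi_k-\sum_{|j|\le K}\mathsf U_{jk}e_j\Big\|=\tO(\eps).
\]
Step 3 with $\zeta$ replaced by $1$ shows that the Gram matrix of the $\tilde\psi_k$ is $I+\tO(\eps^{1/2})$ in Hilbert-Schmidt norm. Therefore, in that norm,
\[
\mathsf U^*\mathsf U=I+\tO(\eps^{1/2}),\qquad\mathsf U^*Z_K\mathsf U=\big(\langle\zeta\tilde\psi_k,\tilde\psi_j\rangle\big)+\tO(\eps^{1/2}).
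\]
If $j$ and $k$ lie on opposite sides of the cut defined by $P$, then $|k|\le|j-k|$. So \eqref{U} gives $\|[\mathsf U,P]\|_2=\tO(\eps^2)$. Let $\mathsf V$ be the unitary factor in the polar decomposition of the block-diagonal part of $\mathsf U$. It commutes with $P$, and $\|\mathsf V-\mathsf U\|_2=\tO(\eps^{1/2})$. Thus $Z'':=\mathsf V^*Z_K\mathsf V$ is a contraction with $\mathsf E_\ell(Z'')=\mathsf E_\ell(Z_K)$. It agrees with $Z'$ in the places \eqref{places}, up to $\tO(\eps^{1/2})$ in Hilbert-Schmidt norm.

\emph{Step 5: comparison.} Let $\ell\le L^2$. Rotate each word in \eqref{El} cyclically so that it starts with $PZ''P^\perp$. Then replace $Z''$ by $Z'$ one factor at a time, from left to right. The first replacement costs at most
\[
\|P(Z''-Z')P^\perp\|_2\,\|P^\perp Z''P\|_2=\tO(\eps^{1/2}).
\]
At each later replacement, the product to the left has Hilbert-Schmidt norm $O(\sqrt L)$. Its columns are negligible outside $|j|\le(\ell+1)K_0\le K/4$, because $Z'$ is banded. So only the rows $|j|\le K/4$ of $Z''-Z'$ enter, and the cost is again $\tO(\eps^{1/2})$. There are $\tO(1)$ replacements in total. Define $\mathsf E_\ell(Z')$ on $\ell^2(\mathbb Z)$ by the right-hand side of \eqref{El}. Then $|\mathsf E_\ell(Z')|\le C\ell^2L(\varrho+o(1))^{\ell-2}$, so the terms with $\ell>L^2$ are negligible here too. Hence
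\[
E_n=E'+\tO(\eps^{1/2}),\qquad E':=\sum_{\ell\geq2}\frac{\mathsf E_\ell(Z')}\ell .
\]

\emph{Step 6: the Toeplitz model.} Fix $n$ and put $h:=\log(1-\tilde\zeta)$, which is smooth and periodic. The strong Szeg\H o theorem \cite{BS} states that the $M\times M$ Toeplitz determinants of $e^h$ satisfy
\[
\log\det T_M(e^h)-M\hat h_0\to\sum_{d\ge1}d\,\hat h_d\hat h_{-d},\qquad\mbox{as }M\to\infty .
\]
The left-hand side equals $\sum_\ell\ell^{-1}\tr\big(T_M(\tilde\zeta^\ell)-T_M(\tilde\zeta)^\ell\big)$. Expanding as in \eqref{El} shows that it converges to a sum of two contributions, one from each end of the interval of indices. Reflection of the indices transposes $Z'$, so each contribution equals $E'$. Therefore
\[
E'=\frac12\sum_{d\ge1}d\,\hat h_d\hat h_{-d}=-\frac1{8\pi^2}\iint h'(\theta)h'(\theta')\log|e^{i\theta}-e^{i\theta'}|\,d\theta\,d\theta' .
\]
Up to a negligible error, $h'$ is a sum of bumps $-\varsigma_r\lambda_r\G(-\varsigma_r\lambda_r(\theta-\theta_r),v_r)$. The $r$th bump has total mass $\varsigma_rv_r$. Its self-interaction in the double integral is $J(v_r)-v_r^2\log\lambda_r+O(\eps)$. The interaction of two different bumps is $\varsigma_r\varsigma_{r'}v_rv_{r'}\log|e^{i\theta_r}-e^{i\theta_{r'}}|+O(\eps)$. This proves the lemma.
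\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
In \eqref{split} with $k=n$, use Lemma \ref{mean} for $\tr(Pf)$, Lemma \ref{PR} and \eqref{calR} for $\tr(PR)$, and Lemma \ref{E} for $E_n$. Since
\[
\log\lambda_r=\tfrac12\log n+\log\big(\sqrt2\,\sigma(\z_r)\sin\gamma_r\big),\qquad e^{i\theta_r}=\phi(\z_r),
\]
the sum of the three contributions is \eqref{main2}.
\end{proof}

\end{document}
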